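\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,mdframed}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{observation}[lemma]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\LFP}{\textsf{LFP}}
\newcommand{\IFP}{\textsf{IFP}}
\newcommand{\DP}{\textsc{Disjoint Paths}}

\begin{document}
\title{Disjoint Paths is Definable in Fixed-Point Logic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the $k$-\DP\ problem we are given an undirected graph and $k$ pairs of terminals, and we ask for $k$ vertex-disjoint paths that join the pairs. We prove that for every fixed $k$ the problem is definable in least fixed-point logic on the class of all finite graphs, with no linear order and no counting. Thus the arbitrary choices made by the algorithm of Robertson and Seymour can be avoided. Grohe's definable structure theory gave definability results of this kind for graphs that exclude a minor. It follows from our theorem that topological minor containment, membership in any immersion-closed class, and all of first-order logic with disjoint-paths predicates are definable in fixed-point logic. In particular, each of these properties is determined by the Weisfeiler--Leman algorithm of some fixed dimension. We also show that for $k$-\DP\ this dimension must grow at least linearly with $k$.
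\end{abstract}

\section{Introduction}

Many graph algorithms contain an instruction of the form ``pick a vertex''. On a computer this is harmless, because the input comes in some order. A procedure that has to treat symmetric vertices alike cannot follow such an instruction. The standard model of such procedures is \emph{least fixed-point logic} (\LFP), the extension of first-order logic by inductive definitions. On ordered graphs, \LFP\ expresses exactly the polynomial-time properties~\cite{Imm86,Var82}. Without an order it is weaker. Even its extension by counting misses polynomial-time properties of graphs of maximum degree three~\cite{CFI92}. One may therefore ask, for each of the basic polynomial-time problems, whether choices are needed to solve it. For maximum matching and linear programming they are not, provided that counting is allowed~\cite{ADH15}. In this paper we consider the central problem of algorithmic graph minor theory.

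\begin{mdframed}
$k$-\DP\\
\textbf{Input:} An undirected graph $G$ and distinct vertices $x_1,\dots,x_{2k}$, called terminals.\\
\textbf{Question:} Are there pairwise vertex-disjoint paths $P_1,\dots,P_k$ such that $P_i$ joins $x_{2i-1}$ to $x_{2i}$?
\end{mdframed}

Robertson and Seymour~\cite{RS95} solve this problem in polynomial time by repeatedly picking and deleting an \emph{irrelevant} vertex. Their method depends heavily on choice. In a highly symmetric instance every non-terminal vertex may be irrelevant, and of course we cannot delete them all. Grohe~\cite{Gro17} showed that on graphs that exclude a fixed minor, choices can always be avoided: there, fixed-point logic with counting captures polynomial time. However, the input of $k$-\DP\ is an arbitrary graph, and by~\cite{CFI92} Grohe's theorem fails already for graphs that exclude a topological minor. This leaves the following question.

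\begin{mdframed}
Is $k$-\DP\ definable in fixed-point logic on all graphs?
\end{mdframed}

To the best of our knowledge the answer was not known for any $k\ge3$, even with counting. We show that it is yes, and that counting is not needed.

\begin{theorem}\label{thm:main}
For every $k\geq 1$ there is an \LFP\ formula $\mathsf{dp}_k$ in the language of graphs such that, for every finite graph $G$ and all distinct $x_1,\dots,x_{2k}\in V(G)$, we have $G\models \mathsf{dp}_k(x_1,\dots,x_{2k})$ if and only if $(G,x_1,\dots,x_{2k})$ is a yes-instance of $k$-\DP.
\end{theorem}

\noindent\textbf{Remarks to Theorem~\ref{thm:main}.}
The formula has access only to adjacency and equality. The theorem has no analogue for directed graphs unless $\mathsf P=\mathsf{NP}$, since the directed problem is $\mathsf{NP}$-complete for $k=2$~\cite{FHW80}. Our proof gives no explicit bound on the length of $\mathsf{dp}_k$.

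\medskip
Many other properties can be written in terms of disjoint paths. The logic $\mathsf{FO}+\mathsf{dp}$ of Schirrmacher, Siebertz and Vigny~\cite{SSV23} extends first-order logic by predicates which state that given pairs of vertices are joined by internally disjoint paths.

\begin{theorem}\label{thm:cons}
The following are definable in \LFP\ on the class of all finite graphs.
\begin{enumerate}
\item[(a)] Every formula of $\mathsf{FO}+\mathsf{dp}$.
\item[(b)] For every finite family $\mathcal F$ of graphs and every $d\ge 0$, the property that some $d$ or fewer vertices can be deleted so that no member of $\mathcal F$ remains as a topological minor.
\item[(c)] Every class of graphs that is closed under immersion.
\end{enumerate}
\end{theorem}

Every \LFP-definable property is determined by the Weisfeiler--Leman algorithm of some fixed dimension~\cite{CFI92}, or equivalently by the numbers of homomorphisms from graphs of some bounded treewidth~\cite{Dvo10}. Hence, for every $H$, this algorithm in a suitable dimension tells the graphs that contain a subdivision of $H$ from those that do not. This holds although, for $H=K_5$ say, no fixed dimension decides isomorphism among the graphs without such a subdivision. Our last result shows that the dimension has to depend on the pattern.

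\begin{theorem}\label{thm:lower}
There is $\varepsilon>0$ such that for every large $k$ there are a yes-instance and a no-instance of $k$-\DP\ that satisfy the same sentences of first-order logic with counting quantifiers and at most $\varepsilon k$ variables. Here the terminals are treated as constants.
\end{theorem}

\subsection{Related Work}

Kolaitis and Vardi~\cite{KV95} studied the definability of disjoint paths problems in directed graphs. They determined which of the fixed subgraph homeomorphism problems of~\cite{FHW80} are expressible in Datalog with inequalities. For undirected graphs the closest work is that of Grohe, who defined the class of $K_5$-minor-free graphs in fixed-point logic~\cite{Gro08} and then extended his theory to all classes with an excluded minor~\cite{Gro17}. We use his main structure theorem as a black box.

On the algorithmic side, the running time for $k$-\DP\ was improved to quadratic in~\cite{KKR12} and to almost linear in~\cite{KPS24}. See~\cite{CGKTW26} for recent bounds on the irrelevant vertex method. Topological minor containment~\cite{GKMW11} and deletion~\cite{FLPSZ20} are fixed-parameter tractable. So is model checking for $\mathsf{FO}+\mathsf{dp}$ and some of its extensions on classes that exclude a topological minor~\cite{SSSTV24,SSSSTV26}. All of these algorithms make arbitrary choices, so they do not yield definability.

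\subsection{Our Methods}

Our approach has a parallel in the work of Fomin, Lokshtanov, Panolan, Saurabh and Zehavi~\cite{FLPSZ20}. To hit topological minors, they need reductions that stay correct after an unknown set of vertices has been deleted. They obtain them by justifying each reduction inside a confined part of the graph. In a flat wall, they find a subwall that is irrelevant whatever the graph looks like outside the wall. Next to a large clique minor, they work behind the unique smallest important separator between the roots and the clique.

A logic faces a similar adversary. Whenever it performs a reduction, it performs all symmetric copies of that reduction at the same moment, and each copy has to survive the others. So we too use only reductions that are valid in every environment.

For clique minors we take the same separators as~\cite{FLPSZ20}; they go back to~\cite{RS95}. We isolate a definable family of them whose far sides do not touch, and remove all these sides at once. The uncrossing step is of the kind used for isolating cuts~\cite{DJPSY94}. For graphs without a large clique minor, we use the small representatives of Baste, Sau and Thilikos~\cite{BST23}. These come from irrelevant vertices that do not depend on what is glued to the boundary.

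\paragraph{Organization of the paper.}
Section~\ref{sec:overview} outlines the proof, and Section~\ref{sec:prelim} collects definitions and known results. Section~\ref{sec:statements} states two lemmas and derives Theorem~\ref{thm:main} from them. The first lemma is proved in Sections~\ref{sec:rep} and~\ref{sec:minor}, and the second in Section~\ref{sec:clique}. Theorems~\ref{thm:cons} and~\ref{thm:lower} are proved in Section~\ref{sec:final}, and Section~\ref{sec:concl} lists open problems.

\section{Overview of our Proof and Techniques}\label{sec:overview}

\paragraph{Graphs with no large clique minor.}
Here $k$-\DP\ reduces to testing for a single unrooted minor: we mark the terminals by attaching cliques that are too large to occur in the graph. To test for a minor, we go bottom-up through Grohe's decomposition, in which every bag comes with a linear order. Without counting there are no numbers on which to write a copy of the part already processed. Instead we replace that part by an equivalent graph whose size is linear in the size of its separator. Such a graph can be written on the separator itself.

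\paragraph{Graphs with a large clique minor.}
Among the smallest separators between the terminals and a large clique minor, take the one nearest to the clique. Behind it, every pairing of the separator can be routed. So we may delete the far side and turn the separator into a clique.

The difficulty is that a formula cannot quantify over clique minors, so it cannot ask which far sides belong to one. We avoid this with the notion of a \emph{pocket}. Its definition mentions only connectivity and a minor test on one definable graph. We prove that the minimal pockets are far sides of the kind just described, and that no two of them touch. We remove all of them simultaneously and repeat until no large clique minor is left.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and Minors}

Graphs are finite, simple and undirected. For $U\subseteq V(G)$, the set $N(U)$ consists of the vertices outside $U$ that have a neighbor in $U$, and $N[U]=U\cup N(U)$. A \emph{model} of $H$ in $G$ assigns pairwise disjoint connected vertex sets, the \emph{branch sets}, to the vertices of $H$, so that adjacent vertices receive sets joined by an edge. A \emph{clique model} is a model of a complete graph.

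\begin{proposition}[{\cite[Section~5]{RS95}}]\label{prop:RS}
Let $J$ be a graph, let $Z\subseteq V(J)$, and let $M$ be a clique model in $J$ with at least $3|Z|$ branch sets. Suppose that every set $U\subseteq V(J)\setminus Z$ that contains a branch set of $M$ satisfies $|N(U)|\ge|Z|$. Then for every partition of $Z$ into nonempty sets $Z_1,\dots,Z_p$ there are pairwise disjoint connected subgraphs $T_1,\dots,T_p$ of $J$ with $V(T_i)\cap Z=Z_i$.
\end{proposition}

The next statement is the division of Frederickson~\cite{Fre87}, obtained from the separator theorem of Alon, Seymour and Thomas~\cite{AST90}.

\begin{proposition}\label{prop:division}
For every $q$ there is an integer $a\geq 1$ with the following property. Let $r\ge2$, and let $J$ be a $K_q$-minor-free graph with $n\ge r$ vertices. Then there are sets $U_1,\dots,U_m$ of size at most $r$ such that $J=\bigcup_i J[U_i]$ and $\sum_i(|\partial U_i|+1)\le an/\sqrt r$. Here $\partial U_i$ is the set of vertices of $U_i$ that also lie in some $U_j$ with $j\neq i$.
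\end{proposition}

\subsection{Boundaried Graphs}

\begin{definition}[\textbf{Equivalence}]
A \emph{boundaried graph} is a pair $(J,B)$ with $B\subseteq V(J)$. Two boundaried graphs $(J,B)$ and $(F,B)$ are \emph{compatible} if $J[B]=F[B]$. In this case $J\oplus F$ is obtained from their disjoint union by identifying the two copies of $J[B]$. Compatible graphs $(J,B)$ and $(J',B)$ are \emph{$q$-equivalent} if, for every $(F,B)$ compatible with them, $J\oplus F$ and $J'\oplus F$ have the same minors on at most $q$ vertices.
\end{definition}

A \emph{piece} of $(J,B)$ is a boundaried graph $(J[U],S)$, where $S$ contains $B\cap U$ and all vertices of $U$ with a neighbor outside $U$. The rest of $J$, together with anything glued to $B$, is just another graph glued to $S$. This gives the following.

\begin{observation}\label{obs:replace}
Replacing a piece of $(J,B)$ by a $q$-equivalent boundaried graph yields a boundaried graph that is $q$-equivalent to $(J,B)$.
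\end{observation}

\begin{proposition}[\cite{BST23}]\label{prop:BST}
For every $q$ there is an integer $c_0\geq1$ such that every boundaried graph $(J,B)$ with no $K_q$ minor is $q$-equivalent to a boundaried graph with at most $c_0(|B|+1)$ vertices.
\end{proposition}

\subsection{Fixed-Point Logic}

We work with \emph{inflationary} fixed-point logic (\IFP), which on finite structures is as expressive as \LFP~\cite{GS86}. In \IFP\ one may define several relations by a simultaneous induction. The relations start empty. In each round we add to them the tuples that satisfy given formulas, and these formulas may refer to the current relations, also under negation. Connectivity and acyclicity are definable in this way.

We also use that \IFP\ is closed under \emph{interpretations} (see~\cite{EF95,Gro17}). Suppose that a structure $A'$ is described inside $A$ by \IFP\ formulas, possibly with parameters. Its elements may be classes of a definable equivalence relation on tuples, taken in a constant number of copies, together with a constant number of new elements. Then every \IFP-definable property of $A'$ is \IFP-definable in $A$.

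\begin{proposition}[\cite{Imm86,Var82}]\label{prop:IV}
On linearly ordered structures, every polynomial-time query is definable in \IFP.
\end{proposition}

\begin{definition}[\textbf{Ordered Treelike Decomposition}~\cite{Gro17}]\label{def:tl}
Let $D$ be a digraph, and let $\sigma$ and $\alpha$ map its nodes to vertex sets of a graph $G$. The out-neighbors of a node are called its \emph{children}. Put
\[
\gamma(t)=\sigma(t)\cup\alpha(t),\qquad \beta(t)=\gamma(t)\setminus\bigcup_{u\text{ child of }t}\alpha(u).
\]
Nodes $u,u'$ are \emph{parallel} if $\sigma(u)=\sigma(u')$ and $\alpha(u)=\alpha(u')$. We call $(D,\sigma,\alpha)$ a \emph{treelike decomposition} of $G$ if the following hold.
\begin{enumerate}
\item $D$ is acyclic.
\item For every node $t$ we have $\alpha(t)\cap\sigma(t)=\emptyset$ and $N(\alpha(t))\subseteq\sigma(t)$.
\item If $u$ is a child of $t$, then $\alpha(u)\subseteq\alpha(t)$ and $\gamma(u)\subseteq\gamma(t)$.
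\item Any two children $u,u'$ of a node are parallel or satisfy $\gamma(u)\cap\gamma(u')=\sigma(u)\cap\sigma(u')$.
\item For every component $A$ of $G$, some node $t$ has $\sigma(t)=\emptyset$ and $\alpha(t)=V(A)$.
\end{enumerate}
The decomposition is \emph{ordered} if every \emph{bag} $\beta(t)$ is equipped with a linear order $\le_t$.
\end{definition}

\begin{proposition}[Definable Structure Theorem~\cite{Gro17}]\label{prop:DST}
For every $q$ there are \IFP\ formulas that define an ordered treelike decomposition in every $K_q$-minor-free graph. Its nodes are vertex tuples of a fixed length, and the formulas define the nodes and arcs of $D$ and the relations $v\in\sigma(t)$, $v\in\alpha(t)$ and $v\le_t w$.
\end{proposition}

\section{Statements of Main Lemmas}\label{sec:statements}

\begin{lemma}\label{lem:minor}
For every graph $H$, the class of graphs that have $H$ as a minor is definable in \IFP.
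\end{lemma}

Lemma~\ref{lem:minor} belongs to Grohe's theory, and we claim no credit for its statement. It is important for us that it holds without counting, so we derive it from Proposition~\ref{prop:DST}. The derivation assumes no bound on the sizes of the sets $\sigma(t)$. The next lemma is our main new step.

\begin{lemma}\label{lem:clique}
For every $k$ there is an \IFP\ interpretation, with the terminals as parameters, that maps each instance $(G,x_1,\dots,x_{2k})$ of $k$-\DP\ to an equivalent instance $(G^\star,x_1,\dots,x_{2k})$ in which $G^\star$ has no $K_{10k}$ minor.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q=10k$, and let $G^\star$ be given by Lemma~\ref{lem:clique}. For $j=1,\dots,2k$ attach to $G^\star$ a clique $Q_j$ on $q+j$ vertices, namely $x_j$ and $q+j-1$ new ones. Call the result $G^+$. It is interpretable in $G$. Let $H$ be the disjoint union of cliques $H_1,\dots,H_{2k}$ with $|V(H_j)|=q+j$, together with one edge between $H_{2i-1}$ and $H_{2i}$ for each $i$. By Lemma~\ref{lem:minor} it suffices to show that $G^\star$ has the required paths if and only if $H$ is a minor of $G^+$.

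If the paths exist, contracting each of them to a single edge exhibits $H$ as a minor.

Conversely, take a model of $H$ in $G^+$. A clique model with at least three branch sets remains a clique model when it is intersected with a suitable block. Since $G^\star$ has no $K_q$ minor, for $H_j$ this block is some $Q_{\pi(j)}$ with $\pi(j)\ge j$. No block $Q_i$ has room for two of these models, because $q+2k<2q$. Thus $\pi$ is injective, and so it is the identity.

It follows that the vertices of $Q_j$ lie in distinct branch sets of $H_j$, one in each. Of these branch sets, only the one that contains $x_j$ can contain or be adjacent to a vertex outside $Q_j$. Hence the branch sets containing $x_{2i-1}$ and $x_{2i}$ are adjacent, and their union contains a path of $G^\star$ between these two terminals. The paths obtained for different $i$ are disjoint.
\end{proof}

\section{Computing Small Representatives}\label{sec:rep}

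Fix $q\ge2$. We first show that representatives as in Proposition~\ref{prop:BST} can be found in polynomial time, however large the boundary is. The algorithm is a reduction system in the sense of~\cite{ACPS93}.

\begin{lemma}\label{lem:compress}
There are an integer $c$ and a polynomial-time algorithm that, given a boundaried graph $(J,B)$, returns a $q$-equivalent boundaried graph. If $J$ has no $K_q$ minor, then the output has at most $c(|B|+1)$ vertices.
\end{lemma}

\begin{proof}
Take $a$ and $c_0$ from Propositions~\ref{prop:division} and~\ref{prop:BST}, and put $r=(2ac_0)^2$. The algorithm has a finite table that lists, for every boundaried graph on at most $r$ vertices, a $q$-equivalent one with the fewest vertices. As long as some piece on at most $r$ vertices has a smaller entry in the table, we replace it by that entry. Every step lowers the number of vertices, so this takes polynomial time. By Observation~\ref{obs:replace} the output $(J',B)$ is $q$-equivalent to the input.

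Suppose that $J$ has no $K_q$ minor. Gluing the graph $J[B]$ to both $J$ and $J'$ shows that $J'$ has none either. Let $n=|V(J')|$, assume that $n\ge r$, and apply Proposition~\ref{prop:division} to $J'$. Each pair $(J'[U_i],\partial U_i\cup(B\cap U_i))$ is a piece that cannot be made smaller. By Proposition~\ref{prop:BST},
\[
|U_i|\le c_0\bigl(|\partial U_i|+|(B\cap U_i)\setminus\partial U_i|+1\bigr).
\]
The sets $(B\cap U_i)\setminus\partial U_i$ are pairwise disjoint. Summing over $i$ gives
\[
n\le c_0\bigl(an/\sqrt r+|B|\bigr)=n/2+c_0|B|.
\]
Hence $n\le 2c_0|B|$, and we may take $c=\max\{r,2c_0\}$.
\end{proof}

The next lemma says that identical pieces need only be counted up to a constant.

\begin{lemma}\label{lem:copies}
Suppose that $(J,B)$ has more than $q^2$ pieces that are copies of the same boundaried graph $(R,S)$, have the same boundary $S$, and are otherwise disjoint. Then deleting the non-boundary vertices of one of these copies yields a $q$-equivalent boundaried graph.
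\end{lemma}

\begin{proof}
Let $(J',B)$ be the result. Suppose first that some component of $R\setminus S$ has at least $q$ neighbors in $S$. Then $J$ and $J'$ both have a $K_{q,q}$ minor, and hence a $K_q$ minor. So both contain every graph on at most $q$ vertices as a minor, and they are $q$-equivalent.

Now suppose that every component of $R\setminus S$ has at most $q-1$ neighbors. Let $H$ be a minor of $J\oplus F$ on at most $q$ vertices, and let $L$ be a minimal subgraph of $J\oplus F$ that has $H$ as a minor. Then $L$ has at most $q$ components. It has maximum degree at most $q-1$, because each branch set spans a tree of $L$ whose leaves are ends of the at most $q-1$ edges to other branch sets.

Consider a component $C$ of $R\setminus S$. A copy of $C$ that meets $L$ either contains a whole component of $L$ or is joined to $N(C)$ by an edge of $L$. So $L$ meets at most $q+(q-1)^2\le q^2$ copies of $C$, and some copy is unused. Exchanging this copy with the one to be deleted is an automorphism of $J\oplus F$. Doing so for each $C$ moves $L$ into $J'\oplus F$. The converse is clear, since $J'$ is a subgraph of $J$.
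\end{proof}

\section{Minor Testing without Counting}\label{sec:minor}

\begin{proof}[Proof of Lemma~\ref{lem:minor}]
Let $q=\max\{2,|V(H)|\}$, and evaluate the formulas of Proposition~\ref{prop:DST} in the input graph $G$. Whether they define an ordered treelike decomposition can be checked in \IFP. If they do not, then $G$ has a $K_q$ minor and we accept. So assume that they do.

Add a root $t_0$ with $\sigma(t_0)=\emptyset$ and $\alpha(t_0)=V(G)$. Its children are the nodes that satisfy condition~5 of Definition~\ref{def:tl} for some component of $G$. By conditions 2--4, for every node $t$ the bag $\beta(t)$ contains $\sigma(t)$, and it contains $\sigma(u)$ for every child $u$. Moreover, $G[\gamma(t)]$ is obtained from $G[\beta(t)]$ by gluing on $G[\gamma(u)]$ along $\sigma(u)$, for one child $u$ from each class of parallel children.

\paragraph{Records.}
Let $c$ be the constant of Lemma~\ref{lem:compress}, and write $[c]=\{1,\dots,c\}$. A \emph{record} for a node $t$ is a graph whose vertex set is contained in $(\sigma(t)\times[c])\cup[c]$ and that is $q$-equivalent to $(G[\gamma(t)],\sigma(t))$. Here $(v,1)$ stands for the boundary vertex $v$. A record is described by a constant number of relations of arity at most two on $\sigma(t)$. Hence a constant number of relation variables, each with $t$ as an extra argument, can store one record for every node.

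We fill in these relations by an inflationary induction, which also maintains the set of finished nodes. In each round we process every unfinished node $t$ whose children are all finished, and we mark it as finished. Since $D$ is acyclic, every node is processed exactly once.

\paragraph{Processing a node.}
The \emph{code} of a child $u$ of $t$ consists of the set $\sigma(u)$ and the record of $u$. It is a tuple of relations on the ordered set $\beta(t)$. So a first-order formula can compare codes lexicographically with respect to $\le_t$.

Parallel children may have different codes. We assign to each child the least code in its parallel class, and we call two children \emph{similar} if they are assigned the same code. The similarity classes are linearly ordered by these codes. The \emph{multiplicity} of a similarity class is the number of parallel classes in it, or $q^2$ if that number is larger. Multiplicities are first-order definable from the relations at hand.

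We can therefore interpret, with parameter $t$, a linearly ordered structure $A_t$. Its universe consists of $\beta(t)$, the similarity classes, and a constant number of new elements. Its relations describe $G[\beta(t)]$, the set $\sigma(t)$, and the code and multiplicity of each class.

Consider the following polynomial-time computation on $A_t$.
\begin{enumerate}
\item For each similarity class, glue to $G[\beta(t)]$ as many copies of its record as its multiplicity prescribes. Call the resulting graph $J_t$.
\item Run the algorithm of Lemma~\ref{lem:compress} on $(J_t,\sigma(t))$.
\item If the output has more than $c(|\sigma(t)|+1)$ vertices, report failure. Otherwise use the order to name its vertices by elements of $(\sigma(t)\times[c])\cup[c]$, giving each boundary vertex $v$ the name $(v,1)$.
\end{enumerate}
By Proposition~\ref{prop:IV} and closure under interpretations, the outcome is \IFP-definable in $G$ from $t$ and the records of its children.

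\paragraph{Correctness.}
By Observation~\ref{obs:replace} and Lemma~\ref{lem:copies}, the boundaried graph $(J_t,\sigma(t))$ is $q$-equivalent to $(G[\gamma(t)],\sigma(t))$. So if Step~3 does not fail, it produces a record for $t$. At the first failure, Lemma~\ref{lem:compress} shows that $J_t$ has a $K_q$ minor. Then so does $G$, and we accept.

If no node fails, the record of $t_0$ is a graph on at most $c$ vertices that has the same minors on at most $q$ vertices as $G$. We accept if and only if $H$ is one of them, which is a finite case distinction.
\end{proof}

\section{Removing All Large Clique Minors at Once}\label{sec:clique}

In this section we prove Lemma~\ref{lem:clique}. Fix an instance with graph $G$ and terminal set $X$, where $|X|=2k$. For $U\subseteq V(G)\setminus X$ put $\nu(U)=|N(U)|$. For all $U,W\subseteq V(G)\setminus X$ we have
\begin{align}
\nu(U\cap W)+\nu(U\cup W)&\le\nu(U)+\nu(W),\label{eq:sub}\\
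\nu(U\setminus N[W])+\nu(W\setminus N[U])&\le\nu(U)+\nu(W).\label{eq:pos}
\end{align}
Inequality~\eqref{eq:sub} holds because $\nu(U)=|N[U]|-|U|$ and $|N[U]|$ is submodular. For~\eqref{eq:pos}, note that
\[
N(U\setminus N[W])\subseteq (N(U)\setminus W)\cup(N(W)\cap U),
\]
and add the symmetric bound.

\subsection{The Far Side of a Clique Model}

\begin{definition}[\textbf{Far Side}]
A \emph{large model} is a clique model in $G\setminus X$ with at least $6k$ branch sets. A set $U\subseteq V(G)\setminus X$ \emph{holds} a large model $M$ if it contains a branch set of $M$. The set $U$ is \emph{tight} if $\nu(W)\ge\nu(U)$ whenever $U\subseteq W\subseteq V(G)\setminus X$. Among the sets that hold $M$, choose one that minimizes $\nu$ and, subject to this, has the fewest vertices. We call it the \emph{far side} of $M$ and denote it by $C_M$.
\end{definition}

Since $\nu(V(G)\setminus X)\le2k$, every tight set $U$ has $\nu(U)\le 2k$. Branch sets are connected and pairwise adjacent, which gives the following.

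\begin{observation}\label{obs:hold}
If $U$ holds $M$, then every branch set of $M$ that avoids $N(U)$ is contained in $U$.
\end{observation}

\begin{lemma}\label{lem:far}
Let $M$ and $M'$ be large models.
\begin{enumerate}
\item[(a)] The set $C_M$ is connected and tight.
\item[(b)] Every tight set that holds $M$ contains $C_M$.
\item[(c)] If $C_M$ does not hold $M'$ and $C_{M'}$ does not hold $M$, then $C_M\cap N[C_{M'}]=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Some component of $G[C_M]$ holds $M$, and its neighbors lie in $N(C_M)$. By the choice of $C_M$, this component is all of $C_M$. Every superset of $C_M$ in $V(G)\setminus X$ holds $M$, so $C_M$ is tight.

(b) Let $U$ be tight and hold $M$. The set $N(U)\cup N(C_M)$ has at most $4k<6k$ vertices, so some branch set of $M$ avoids it. By Observation~\ref{obs:hold}, this branch set lies in $U\cap C_M$. Tightness gives $\nu(U\cup C_M)\ge\nu(U)$, and then~\eqref{eq:sub} gives $\nu(U\cap C_M)\le\nu(C_M)$. By the choice of $C_M$ we get $U\cap C_M=C_M$.

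(c) Some branch set of $M$ avoids $N(C_M)\cup N(C_{M'})$, and it lies in $C_M$ by Observation~\ref{obs:hold}. It is connected and is not contained in $C_{M'}$, so it avoids $N[C_{M'}]$. Thus $U=C_M\setminus N[C_{M'}]$ holds $M$. Symmetrically, $U'=C_{M'}\setminus N[C_M]$ holds $M'$. Hence $\nu(U)\ge\nu(C_M)$ and $\nu(U')\ge\nu(C_{M'})$. By~\eqref{eq:pos}, both are equalities. The choice of $C_M$ now gives $U=C_M$.
\end{proof}

\subsection{Pockets}

The definition of a far side refers to a clique model, which a formula cannot name. We now give a substitute that does not.

\begin{definition}[\textbf{Pocket}]
The \emph{torso} of a vertex set $U$ in a graph $J$ is obtained from $J[N[U]]$ by turning $N(U)$ into a clique. A \emph{pocket} is a nonempty, connected, tight set $C\subseteq V(G)\setminus X$ whose torso in $G$ has a $K_{8k}$ minor. A pocket is \emph{minimal} if no proper subset of it is a pocket.
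\end{definition}

We use the torso rather than $G[C]$ because, as the next lemma shows, no branch sets are lost when we pass to a smaller set.

\begin{lemma}\label{lem:torso}
If $U$ contains a branch set of a model of $K_p$ in a graph $J$, then the torso of $U$ in $J$ has a $K_p$ minor.
\end{lemma}

\begin{proof}
Every branch set meets $N[U]$. Intersect each of them with $N[U]$. A branch set contained in $U$ is unchanged, and it keeps its edges to all the others. For any other branch set, every component of the intersection meets $N(U)$. Since $N(U)$ is a clique in the torso, these intersections are connected and pairwise adjacent there.
\end{proof}

\begin{lemma}\label{lem:pockets}
\begin{enumerate}
\item[(a)] If there is no pocket, then $G$ has no $K_{10k}$ minor.
\item[(b)] For every minimal pocket $C$ there is a large model $M$ in $G[C]$ with $C=C_M$.
\item[(c)] If $C$ and $C'$ are distinct minimal pockets, then $C\cap N[C']=\emptyset$.
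\end{enumerate}
\end{lemma}

\begin{proof}
(a) A model of $K_{10k}$ has at least $8k$ branch sets that avoid $X$, and they form a large model $M$. By Lemmas~\ref{lem:far}(a) and~\ref{lem:torso}, the set $C_M$ is a pocket.

(b) Let $J$ be the torso of $C$, and take a model of $K_{8k}$ in $J$. At least $6k$ of its branch sets avoid $N(C)$. They lie in $C$, so they form a large model $M$ in $G[C]$. Lemma~\ref{lem:far}(b) gives $C_M\subseteq C$.

The edges of $J$ that are not in $G$ have both ends outside $C$. Therefore $C_M$ has the same torso in $J$ as in $G$. By Lemma~\ref{lem:torso}, applied in $J$, this torso has a $K_{8k}$ minor. Together with Lemma~\ref{lem:far}(a), this shows that $C_M$ is a pocket. Since $C$ is minimal, $C=C_M$.

(c) Write $C=C_M$ and $C'=C_{M'}$ as in (b). If $C'$ held $M$, then Lemma~\ref{lem:far}(b) would give $C\subseteq C'$, contrary to the minimality of $C'$. Symmetrically, $C$ does not hold $M'$. Now apply Lemma~\ref{lem:far}(c).
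\end{proof}

\subsection{The Simultaneous Reduction}

To \emph{bypass} a set $C\subseteq V(G)\setminus X$ is to delete $C$ and turn $N(C)$ into a clique. Call $C$ \emph{universal} if, for every collection of disjoint pairs of vertices of $N(C)$, the graph $G[N[C]]$ has disjoint paths that join the pairs and have all their inner vertices in $C$. This property does not depend on anything outside $N[C]$.

\begin{lemma}\label{lem:bypass}
Bypassing all minimal pockets simultaneously yields an equivalent instance of $k$-\DP.
\end{lemma}

\begin{proof}
We first show that every minimal pocket $C$ is universal. Let $M$ be as in Lemma~\ref{lem:pockets}(b), and put $Z=N(C)$. The model $M$ has at least $6k\ge3|Z|$ branch sets. As $C=C_M$, every subset of $C$ that holds $M$ has at least $|Z|$ neighbors, and these all lie in $N[C]$. So Proposition~\ref{prop:RS} applies to $G[N[C]]$ and $Z$. We use it for the partition of $Z$ into the given pairs and singletons, and obtain the required paths.

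Next we show that bypassing one universal set $C$ preserves the answer. Given a solution before the bypass, replace each maximal passage through $C$ by the edge between its two ends in $N(C)$. Conversely, take a solution after the bypass in which all paths are induced. Each path has at most two vertices in the clique $N(C)$, so the clique edges that are used form a matching. Since $C$ is universal, we can replace them by disjoint paths with inner vertices in $C$.

Finally, bypass the minimal pockets one after another, in any order. By Lemma~\ref{lem:pockets}(c), bypassing $C$ deletes no vertex of $N[C']$ for another minimal pocket $C'$, and it adds no edge incident with $C'$. So $C'$ keeps its neighborhood and remains universal. Hence every step preserves the answer, and the result is the same as that of the simultaneous bypass.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:clique}]
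A pocket $C$ is a component of $G\setminus N(C)$, and $|N(C)|\le2k$. So it is \emph{named} by a list of at most $2k$ vertices that enumerates $N(C)$, together with one vertex of $C$. Membership in the named set is \IFP-definable.

Let $C$ be a named set that avoids $X$. It fails to be tight if and only if there is a set $S$ of fewer than $|N(C)|$ vertices, disjoint from $C$, such that the component of $G\setminus S$ that contains $C$ avoids $X$. This condition is \IFP-definable. The torso of $C$ is interpretable from its name, so by Lemma~\ref{lem:minor} we can express that it has a $K_{8k}$ minor. Hence the names of pockets are \IFP-definable. By quantifying over names, so are the names of minimal pockets.

We now run an inflationary induction with a unary relation $\mathsf{Del}$ and a binary relation $\mathsf{Add}$. The \emph{current graph} has vertex set $V(G)\setminus\mathsf{Del}$, and its edges are the edges of $G$ and the pairs in $\mathsf{Add}$ that lie within this set. In each round we evaluate the formulas above in the current graph. For every minimal pocket $C$, we put the vertices of $C$ into $\mathsf{Del}$ and all pairs of distinct vertices of $N(C)$ into $\mathsf{Add}$.

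Terminals are never deleted, and by Lemma~\ref{lem:bypass} each round preserves the answer. A round deletes at least one vertex as long as a pocket exists. So the current graph $G^\star$ at the fixed point has no pocket. By Lemma~\ref{lem:pockets}(a) it has no $K_{10k}$ minor.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Proofs of Theorems~\ref{thm:cons} and~\ref{thm:lower}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:cons}]
(a) It suffices to define the predicates for internally disjoint paths, whose ends may coincide. We distinguish, for each path, whether it has no inner vertex, exactly one, or at least two. In the last two cases we quantify over its first and last inner vertex. What remains is an instance of \DP\ with distinct terminals, in the graph obtained by deleting the ends of all paths and the inner vertices of the paths with exactly one. Theorem~\ref{thm:main} applies to this instance.

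(b) That $H$ is a topological minor of a graph is expressed by quantifying over $|V(H)|$ branch vertices and asking for internally disjoint paths between them. By (a) this is definable. We relativize the formula to the complement of at most $d$ existentially quantified vertices.

(c) Graphs are well-quasi-ordered by immersion~\cite{RS10}, so it suffices to define that a fixed graph $H$ is immersed in $G$. Quantify over an injection $\phi\colon V(H)\to V(G)$. We have to express that there are edge-disjoint paths joining $\phi(u)$ to $\phi(v)$, one for each $uv\in E(H)$.

Take the line graph of $G$. For each $uv\in E(H)$ add a pair of new terminals, one adjacent to all edges at $\phi(u)$ and the other to all edges at $\phi(v)$. This graph is interpretable in $G$. It has vertex-disjoint paths between the new pairs if and only if $G$ has the required edge-disjoint paths.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
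We adapt the construction of Cai, F\"urer and Immerman~\cite{CFI92}. Let $B$ be a connected simple cubic graph on $n$ vertices, and fix an edge $e_0$ of $B$. For each vertex $v$, number its incident edges $1,2,3$, and let $A_v$ be the set of the four maps from these edges to $\{0,1\}$ with even sum.

The graph $G_0$ has a \emph{row} for every $v\in V(B)$ and $a\in A_v$, which is a path on the three vertices $(v,a,1),(v,a,2),(v,a,3)$. Suppose that $e=uv$ is edge number $i$ at $u$ and edge number $j$ at $v$. Then we join $(u,a,i)$ to $(v,a',j)$ whenever $a(e)=a'(e)$. The graph $G_1$ is defined in the same way, except that for $e=e_0$ we require $a(e)\ne a'(e)$. To both graphs we add $9n/2$ pairs of terminals.
\begin{itemize}
\item For each $v$ there are three pairs. In each of them, one terminal is adjacent to all vertices $(v,a,1)$ and the other to all vertices $(v,a,3)$.
\item For each $e=uv$ as above there is one pair. One terminal is adjacent to all vertices $(u,a,i)$ and the other to all vertices $(v,a',j)$.
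\end{itemize}

There are $12n$ non-terminal vertices. In a solution, a path of the first kind has at least three inner vertices, and if it has exactly three then they form a row of $v$. A path of the second kind has at least two inner vertices. These lower bounds add up to $9n+3n=12n$, so they all hold with equality.

A solution therefore leaves exactly one row $a_v$ of each $v$ to the paths of the second kind, and for every edge $uv$ the rows $a_u$ and $a_v$ are joined. Conversely, any such choice of rows gives a solution. In $G_0$ we can choose the zero map everywhere. In $G_1$ no choice works: the sum of all values $a_v(e)$ is even when we group it by vertices, and it would be odd when we group it by edges.

The two instances arise from the two vertex-colored graphs that~\cite{CFI92} associates with $B$, by the same first-order interpretation. This interpretation uses three copies of each middle vertex and new elements for the terminals, and translating a sentence along it costs only a constant number of extra variables. If $B$ is an expander, the two colored graphs agree on all sentences with counting quantifiers and $\Omega(n)$ variables~\cite{CFI92}. Hence so do our instances. Given $k$, we take the largest even $n$ with $9n/2\le k$ and supply the missing terminal pairs as isolated edges.
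\end{proof}

\section{Conclusion and Future Directions}\label{sec:concl}

We have shown that $k$-\DP\ can be solved on all graphs without breaking symmetry and without counting. Three questions remain open.

First, Theorem~\ref{thm:lower} shows that $\Omega(k)$ variables are necessary, while our upper bound is not explicit. Are polynomially many variables enough? Second, Lemma~\ref{lem:minor} is the only place where we use the Definable Structure Theorem, whose proof is very long. Is there a direct proof of this lemma from irrelevant vertex arguments? Third, are the versions of \DP\ that prescribe the lengths of the paths modulo a fixed integer definable as well?

\end{document}
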